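\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\key}{\operatorname{key}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\poly}{\operatorname{poly}}

\title{Dynamic Minimum-Cost Flow in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider exact minimum-cost flow in a directed graph whose edges are inserted and deleted one unit of capacity at a time. The textbook solution runs one shortest path computation per update, which costs $\Theta(n^2)$ on dense graphs. Algebraic data structures beat this bound for the special cases of reachability, matching and distances. They rely on each update being a low-rank change of a small matrix. An augmenting path, however, can reverse $\Omega(n)$ arcs of the residual graph.

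We give the first fully dynamic minimum-cost flow algorithm with truly subquadratic update time. For integer costs in $[-W,W]$ and polynomially bounded capacities, it maintains an explicit minimum-cost maximum flow and an optimal dual solution in $O((nW)^{2-\epsilon})$ amortized time, for an absolute constant $\epsilon>0$. It is Monte Carlo randomized and works against an adaptive adversary.

We do not try to keep an algebraic object up to date. We keep outdated path-counting tables and use them only to tell Dijkstra's algorithm where to look. Duality shows that, among the many wrong arcs in such a table, only few can give wrong advice about a given range of distances, and random spot checks keep their effect small.
\end{abstract}

\tableofcontents

\section{Introduction}

A dynamic graph algorithm should repair its solution after a small change without reading the whole graph again. For dense directed graphs on $n$ vertices, the goal is thus an update time of $O(n^{2-\epsilon})$. It has been reached for reachability \cite{San04,BNS19}, for the size of a maximum matching and for vertex connectivity \cite{San07,BKZ26}, and for exact distances \cite{San05,KS23,BK23,BKP26}. Reachability, bipartite matching, $st$-vertex connectivity and distances are all special cases of \emph{minimum-cost flow}. For this common generalization, the best fully dynamic exact algorithm we know of is the textbook one. After a unit change of one capacity, it runs Dijkstra's algorithm on the residual graph and augments along one cycle \cite{AMO93}.

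Improving on this requires fast matrix multiplication, since already dynamic reachability does so under the combinatorial Boolean matrix multiplication conjecture \cite{AV14}. The two known algebraic methods each meet an obstacle.

\paragraph{Maintaining a Matrix}
The first method encodes the problem in a matrix and maintains its inverse, determinant or rank \cite{San04,San07,BNS19}. Recently, van den Brand, Karczmarz and Patel \cite{BKP26} maintained the Frobenius form instead, and obtained exact distances in $O(n^{1.58})$ time. Minors of an $n\times n$ matrix describe \emph{vertex-disjoint} paths. To let $b$ units of flow pass through a vertex, the standard encodings use $b$ rows for it. In a dense graph with unit edge capacities, the matrix then has dimension $\Theta(n^2)$, and nothing is gained.

\paragraph{Maintaining the Residual Graph}
The second method keeps the flow explicitly and stores the residual graph in a dynamic distance oracle. The dimension is now $O(n)$. But a single augmentation may reverse $\Omega(n)$ arcs, which is a change of full rank. Rebuilding the oracle takes $n^\omega$ time, where $\omega$ is the matrix multiplication exponent. We can afford this only once in more than $n^{\omega-2}$ updates, and in between the oracle may be wrong about more than $n$ arcs.

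We follow the second method, but we never repair most of these errors. Our tables only propose arcs, and every distance is certified by an explicit path of the current residual graph. A wrong table entry then costs time instead of correctness. The main work is to show that it costs little time.

\subsection{Our Results}

An \emph{update} names two vertices and a cost, and raises or lowers by one the capacity of the edge with these endpoints and this cost. This includes inserting and deleting edges of unit capacity. We assume that the sum of all capacities stays below a known polynomial in $n$.

\begin{theorem}\label{thm:main}
There is a constant $\epsilon>0$ such that the following holds. Let $G$ be a directed graph with $n$ vertices, terminals $s,t$, integer capacities, and integer costs in $[-W,W]$, where $W\ge1$. There is a Monte Carlo randomized data structure that explicitly maintains a minimum-cost maximum $st$-flow, optimal dual potentials and a minimum $st$-cut. After $O((nW)^{2.4})$ preprocessing time, each update takes $O((nW)^{2-\epsilon})$ amortized time. The answers and the time bound hold with high probability over polynomially many updates, also against an adaptive adversary.
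\end{theorem}

The update time is truly subquadratic for all $W\le n^{\epsilon/2}$. The flow value is unrestricted, and negative costs and negative cycles are allowed. With isolated terminals, the theorem maintains a minimum-cost circulation. By the standard reductions it covers maximum-weight bipartite $b$-matching and edge-disjoint $st$-paths of minimum total length. Exact distances are the case of one unit of flow. Figure~\ref{fig:bounds} lists the earlier bounds.

\begin{figure}[ht]
\centering
\begin{tabular}{l|c|c}
Problem & Update time & Reference\\\hline
$st$-reachability & $n^{1.406}$ & \cite{BNS19}\\
Distance between two vertices & $n^{1.58}$ & \cite{BKP26}\\
Single-source distances & $n^{1.933}$ & \cite{BK23}\\
Minimum-cost flow & $n^2$ & \cite{AMO93}\\
\textbf{Minimum-cost flow} (amortized) & $n^{2-\epsilon}$ & \textbf{Theorem~\ref{thm:main}}
\end{tabular}
\caption{Fully dynamic exact algorithms on dense digraphs with constant costs. The exponents are those of the cited papers. The recent bound $\omega\le9/4$ \cite{Ope26} lowers the algebraic ones, but not the textbook bound.}
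\label{fig:bounds}
\end{figure}

Our $\epsilon$ is very small, and we do not optimize it. The proof needs only $\omega<2.372$ \cite{ADV25}. Unlike the other bounds in Figure~\ref{fig:bounds}, ours is amortized. Worst-case bounds and polynomially large costs remain open.

\subsection{Further Related Work}

Static minimum-cost flow takes almost-linear time \cite{CKL22,BCK23}. Under insertions only or deletions only, thresholded and approximate versions can be solved in almost-linear total time \cite{CKL24,BCK24}. For exact maximum flow, Gupta and Khan \cite{GK18} record the bound of one graph search per update, and Goranci and Henzinger \cite{GH23} treat insertions. See \cite{GKP26} for a recent account and \cite{CKS26} for algebraic sensitivity oracles. Under the OMv conjecture, exact maximum flow needs $n^{1-o(1)}$ time per update \cite{Dah16}. The quadratic lower bound for distances with large weights \cite{AV14} rested on the APSP conjecture, which has since been refuted \cite{AV26}.

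We use several known ideas. Counting paths in a DAG under lazy rank-one updates is due to King and Sagert \cite{KiS02} and Demetrescu and Italiano \cite{DI05}. Sampling vertices to hit long paths is due to Ullman and Yannakakis \cite{UY91}. Paying for a hard query and remembering it, so that hard queries are rare, resembles the matrix-vector data structure of Larsen and Williams \cite{LW17}. Our spot checks resemble Clarkson's sampling of constraints \cite{Cla95}. Lemmas~\ref{lem:difference} to~\ref{lem:crossing} are instances of classical exchange and duality arguments for flows.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Complexity}
We work on a word RAM with logarithmic word size, and $\tO$ hides polylogarithmic factors. Matrices of dimension $N$ over a prime field of polynomial size are multiplied in $O(N^{2.372})$ time \cite{ADV25}. A minimum-cost flow with $m$ edges and polynomially bounded integer data is found in $m^{1+o(1)}$ time \cite{BCK23}. Optimal duals follow from one shortest path computation with negative weights, in $\tO(m)$ time with high probability \cite{BNW22}.

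Pairs in $\Z^2$ are added coordinatewise and \emph{compared lexicographically}. We write $x^+=\max\{x,0\}$.

\paragraph{Networks and States}
A \emph{network} on a set $V$ of $n$ vertices has capacities $\capa:V^2\to\Z_{\ge0}$ and costs $c:V^2\to\{-1,0,1\}$. We require that $c(a,b)=-c(b,a)$ and that only $O(n)$ pairs have nonzero cost. A \emph{circulation} is a function $f:V^2\to\Z$ with $f(a,b)=-f(b,a)$, $f\le\capa$, and $\sum_bf(a,b)=0$ for all $a$. Its cost is $\frac12\sum c(a,b)f(a,b)$.

Let $\res=\capa-f$. The arc $(a,b)$ is \emph{residual} if $\res(a,b)>0$. A potential $p:V\to\Z$ is \emph{feasible} if $p(b)\le p(a)+c(a,b)$ on all residual arcs. A circulation is optimal if and only if it has a feasible potential. By complementary slackness, such a potential is feasible for every optimal circulation.

A \emph{state} is a triple $X=(\capa_X,f_X,p_X)$ of capacities, an optimal circulation and a feasible potential. The current state is written $(\capa,f,p)$. Replacing each value of $p$ by its rank among the distinct values preserves feasibility, because $|c|\le1$. So we keep the current potential in $[0,n-1]$.

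\begin{lemma}\label{lem:network}
It suffices to prove Theorem~\ref{thm:main} for optimal circulations and feasible potentials in networks as above, with $W=1$.
\end{lemma}
\begin{proof}
Let $U$ exceed the total capacity at all times. Put $u_0=u$ for each vertex $u$. Add a path $u_0,u_1,\dots,u_W$ of arcs of cost $1$ and a path $u_0,u_{-1},\dots,u_{-W}$ of arcs of cost $-1$. An edge from $u$ to $v\ne u$ of cost $i$ becomes an arc $(u_i,v)$ of cost $0$ and the same capacity. (Loops are trivial to handle.) Finally, add a path from $t$ to $s$ consisting of $nW+1$ arcs of cost $-1$. All added paths have capacity $U$. The network has $O(nW)$ vertices, and an update changes one capacity by one.

Every simple augmenting path of $G$ costs less than $nW+1$, so optimal circulations give minimum-cost maximum flows. Every residual edge of $G$ corresponds to a residual path of the same cost, so a feasible potential restricts to an optimal dual solution. The return path is never saturated, so $p(t)-p(s)>nW$. Hence the potentials of the original vertices have a gap of more than $W$ between $p(s)$ and $p(t)$. No residual edge crosses this gap upward, which gives a minimum cut.
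\end{proof}

\paragraph{Searches}
For a root $r$ and an integer $1\le D\le n+1$, a \emph{search} computes
\[
\pi(v)=\min\{p(r)+\dist(r,v),\ p(v)+D\}
\]
for all $v$, where $\dist$ is the distance in the residual graph. It also computes a shortest path to each $v$ with $\pi(v)<p(v)+D$. The potential $\pi$ is feasible and has values in $[0,2n]$. Dijkstra's algorithm performs a search in $O(n^2)$ time.

\begin{lemma}\label{lem:update}
An update can be processed with at most one search in the old state and $\tO(n)$ further time. The circulation changes along at most one simple cycle.
\end{lemma}
\begin{proof}
Suppose $\capa(a,b)$ increases. If $D=p(b)-p(a)-c(a,b)\le0$, nothing needs to be done. Otherwise search from $b$ with this $D$. If $\pi(a)=p(a)+D$, then $\pi$ satisfies the new arc. If not, push one unit along the shortest path from $b$ to $a$ and then along $(a,b)$, which becomes saturated again.

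Suppose $\capa(a,b)$ decreases. If $(a,b)$ is residual, nothing needs to be done. Otherwise it lies on a flow-carrying cycle, so there is a residual path from $a$ to $b$. Also $p(a)\le p(b)+1$, as $(b,a)$ is residual. A search from $a$ with $D=n+1$ therefore reaches $b$. Push one unit along the shortest path and back along $(b,a)$.

In both cases the path is tight for $\pi$, so $\pi$ is feasible afterwards.
\end{proof}

\paragraph{Parameters}
We split the updates into \emph{phases} of $K=\lceil n^{0.4}\rceil$ updates. A pair of vertices is \emph{updated} if one of its two capacities has changed in the current phase. Let $z=\Theta(n^\delta)$ be a power of two, for a small constant $\delta>0$ fixed at the very end. The exponent hidden in $z^{O(1)}$ never depends on $\delta$. We omit roundings of quantities such as $n/z$.

\section{Technical Overview}

By Lemma~\ref{lem:update}, we need to run Dijkstra's algorithm while relaxing only $n^{2-\epsilon}$ arcs. Arcs of nonzero cost and arcs whose flow has changed recently are few, so we relax all of them. The remaining arcs have cost zero, and there may be $\Theta(n^2)$ of them.

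\subsection{Tables as Advice}

We refine the distance $\pi(v)$ to a label $(\pi(v),\rho(v))$, where $\rho$ roughly counts hops. As vertices are finalized, we sort them into \emph{boxes} of similar labels. For each box, we want to know which vertices $v$ should be compared with its members.

Suppose first that we had an exact table of all walks with at most $h$ arcs. Every member of the box is at most $h$ arcs behind one of about $n/h$ random \emph{hubs} with a similar label. We \emph{mark} every vertex that the table reaches from such a hub, at a cost of about $n^2/h$. This marks all out-neighbors of the box. Conversely, a marked vertex has a label not far above the box. We compare it with the members only when Dijkstra's algorithm has ruled out all smaller labels. So each vertex pays for only a few boxes.

Boxes have limited capacity. Only when very many vertices have exactly the same label do we need a box without a limit. For such a box, the mark also names a small part of $V$ that contains a parent.

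\subsection{Outdated Tables}

Our table describes an old state $X$, and many of its arcs have been saturated since. Such an arc is harmless as long as the final labels happen to satisfy it. It does harm only if it leads from a label below the bound predicted by the table to a label above it.

The key fact is that the flow $f-f_X$ moves monotonically with respect to $\pi-p_X$, apart from $K$ units. So at most $O(K)$ saturated arcs cross any given threshold of $\pi-p_X$ (Lemma~\ref{lem:crossing}). We do not know these arcs in advance. Instead, for a small random fraction of the marks, we extract the walk that caused the mark and delete its outdated arcs. This bounds the number of wrong marks by $n^{0.95}z^{O(1)}$ per box.

\subsection{Learning from Expensive Searches}

Two problems remain. First, boxes are defined by $\pi$, whereas the key fact concerns $\pi-p_X$. The two agree up to a shift only on vertices whose values of $p_X$ are close together. So each vertex gets its own old state, its \emph{home}, in which it lay near one of few boxes. The table takes the arcs into a vertex from its home. If a search meets many vertices without a home, we abort it and make the current state their home. Vertices never lose their home during a phase, so this is rare.

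Second, shortest paths also use reversed arcs, which the table does not contain. The heads of these arcs must be treated like hubs, and there may be $\Omega(n)$ of them. But they lie on only $K$ paths per home. If a search meets many of them, we abort it and cut these paths into \emph{blocks}. By the key fact again, almost every block has nearly constant labels in all later searches (Lemma~\ref{lem:blocks}). A block can therefore serve as a single hub.

\section{Reachability Filters}

This section contains all the algebra that we need. The point is that adding a source costs only one lookup per target, however many arcs have been deleted.

\begin{lemma}\label{lem:filter}
Let $\mathcal D$ be a DAG with $n\le N\le\poly(n)$ nodes whose paths have at most $h$ arcs. Let $\mathcal T$ be a set of its sinks, called \emph{targets}. After $\tO(N^{2.372})$ preprocessing time, we can create independent \emph{filters} in $O(N)$ time each. A filter has sets of sources, deleted arcs and marked targets, all initially empty. With $d$ deleted arcs, it supports the following operations.
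\begin{itemize}
\item Add a non-target node as a source, in $O(|\mathcal T|+d)$ time.
\item Delete an arc, in $O(N(d+1))$ time.
\item Mark and return the first unmarked target that is reachable from a source, or report that there is none, in $\tO(d+1)$ time.
\item Return the lexicographically first path from a source to a given reachable target, in $O(N(d+h))$ time.
\end{itemize}
Paths avoid the deleted arcs. The answers are correct with high probability for polynomially many adaptively chosen operations.
\end{lemma}
\begin{proof}
Give each arc $e$ a random weight $w_e$ from a prime field of sufficiently large polynomial size. Let $\mP[x,y]$ be the sum, over all paths from $x$ to $y$, of the product of their weights. We compute $\mP$ by repeated squaring.

Let $\mP'$ be the same matrix for the paths that avoid the deleted arcs. A path uses an arc at most once. So deleting $e=(a,b)$ subtracts $L_eR_e^\top$ from $\mP'$, where $L_e=w_e\mP'[\cdot,a]$ and $R_e^\top=\mP'[b,\cdot]$. We store these vectors, so that $\mP'=\mP-\sum_eL_eR_e^\top$. A row or column of $\mP'$ takes $O(N(d+1))$ time.

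Let $S$ be the set of sources. We maintain $\alpha[y]=\sum_{x\in S}\mP[x,y]$ for all targets $y$, and $\gamma_e=\sum_{x\in S}L_e[x]$ for all deleted arcs $e$. Each node of a balanced binary tree over $\mathcal T$ stores the sum of $\alpha$, and of each $R_e$, over the unmarked targets below it. Adding a source changes only $\alpha$, its sums, and the $\gamma_e$. For the set $I$ of unmarked targets below a tree node, we evaluate
\[
\sum_{x\in S,\,y\in I}\mP'[x,y]=\sum_{y\in I}\alpha[y]-\sum_e\gamma_e\sum_{y\in I}R_e[y]
\]
in $O(d+1)$ time. Descending the tree finds the first reachable unmarked target, and marking it changes $O((d+1)\log N)$ sums. For a path to $y$, we compute the column $\mP'[\cdot,y]$ and walk from a source through nodes with nonzero entries.

Every value that we test is a polynomial of degree at most $h$ in the weights. Distinct paths give distinct monomials, so the polynomial is nonzero exactly when a path exists. The correct answers do not depend on the weights. So we may apply the Schwartz--Zippel lemma \cite{Sch80,Zip79} and a union bound to the sequence of tests that arises when all answers are correct.
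\end{proof}

\section{Comparing Optimal Flows}\label{sec:compare}

During a phase we record some states, called \emph{snapshots}. Some snapshots $X_1,X_2,\dots$ are \emph{homes}, and $X_1$ is the state at the start of the phase. This section shows how the snapshots constrain a later search.

\subsection{Difference Flows}

For two states $X,Y$ of the same phase, define
\[
g_{XY}(a,b)=\min\{(f_Y(a,b)-f_X(a,b))^+,\ \res_X(a,b),\ \res_Y(b,a)\}.
\]
Every arc in the support of $g_{XY}$ is residual in $X$, and its reverse is residual in $Y$.

\begin{lemma}\label{lem:difference}
The nonnegative function $(f_Y-f_X)^+-g_{XY}$ vanishes outside the updated pairs, and its values sum to at most $K$. If the support of $g_{XY}$ is acyclic, then $g_{XY}$ is a sum of at most $K$ simple paths.
\end{lemma}
\begin{proof}
Let $\eta=\capa_Y-\capa_X$, so $\|\eta\|_1\le K$. We have
\begin{align*}
(f_Y-f_X)(a,b)-\res_X(a,b)&=f_Y(a,b)-\capa_X(a,b)\le\eta(a,b),\\
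(f_Y-f_X)(a,b)-\res_Y(b,a)&=f_X(b,a)-\capa_Y(b,a)\le-\eta(b,a).
\end{align*}
So the function is at most $\eta(a,b)^++(-\eta(b,a))^+$ at $(a,b)$. Since $(f_Y-f_X)^+$ conserves flow at every vertex, the total excess of $g_{XY}$ is at most $K$. The last claim is flow decomposition.
\end{proof}

Call a state $Y$ \emph{reduced} if $g_{X_iY}$ has acyclic support for every home $X_i$ recorded so far. We keep the current state reduced by breaking ties between optimal circulations. If there are $j$ homes, let
\[
\Psi_j(f)=\big(\operatorname{cost}(f),\ \|f-f_{X_1}\|_1,\ \dots,\ \|f-f_{X_j}\|_1\big),
\]
ordered lexicographically. We will always choose $f_{X_{j+1}}$ to minimize $\Psi_j$ among \emph{all} circulations for $\capa_{X_{j+1}}$. Note that $f_{X_1}$ minimizes $\Psi_0$.

\begin{lemma}\label{lem:reduced}
Let $S$ be a set of pairs outside which $f_Y$ agrees with all $j$ homes. If $f_Y$ minimizes $\Psi_j$ among the circulations for $\capa_Y$ that agree with it outside $S$, then $Y$ is reduced. Given $S$ and any one of these circulations, a minimizer can be computed in $(j+1)(|S|+n)^{1+o(1)}$ time.
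\end{lemma}
\begin{proof}
Write $f_i=f_{X_i}$. Suppose the support of $g_{X_iY}$ contains a cycle, and let $Z$ be the unit circulation along it. Then $f_i+Z$ respects $\capa_{X_i}$, and $f_Y-Z$ respects $\capa_Y$ and agrees with $f_Y$ outside $S$. Each coordinate of $\Psi_{i-1}$ is a sum of convex functions of single pairs, and $f_Y\ge f_i+1$ on the arcs of $Z$. Hence
\[
\Psi_{i-1}(f_Y-Z)+\Psi_{i-1}(f_i+Z)\le\Psi_{i-1}(f_Y)+\Psi_{i-1}(f_i).
\]
Since $f_i$ minimizes $\Psi_{i-1}$, we get $\Psi_{i-1}(f_Y-Z)\le\Psi_{i-1}(f_Y)$. The next coordinate of $\Psi_j$ is the distance to $f_i$, which is strictly smaller for $f_Y-Z$. This contradicts minimality.

For the computation, minimize one coordinate after the other. Each step is a minimum-cost flow problem with lower and upper bounds and at most two linear pieces per pair. By complementary slackness, its set of minimizers is again described by lower and upper bounds, which we read off from an optimal dual solution.
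\end{proof}

\subsection{Labels and Thresholds}

Fix a search in the current state. A pair is \emph{disputed} if the current circulation and the circulations of the snapshots do not all agree on it. Define
\[
\len(a,b)=\begin{cases}(c(a,b),0)&\text{if the pair is disputed,}\\(c(a,b),1)&\text{otherwise.}\end{cases}
\]
The \emph{label} $\lambda(v)=(\pi(v),\rho(v))$ is the smaller of $(p(v)+D,0)$ and $(p(r),0)+\dist_{\len}(r,v)$. Its first coordinate is the value required by the search, and $0\le\rho(v)<n$. Every residual arc satisfies
\begin{equation}\label{eq:triangle}
\lambda(b)\le\lambda(a)+\len(a,b).
\end{equation}
Throughout, $\lambda$ denotes these true labels, even where the algorithm has not yet found them.

For a snapshot $X$, let $\Delta_X(v)=\lambda(v)-(p_X(v),0)$. An arc $(a,b)$ \emph{rises through} a threshold $\theta\in\Z^2$ if $\Delta_X(a)\le\theta<\Delta_X(b)$.

\begin{lemma}[Few saturated arcs per threshold]\label{lem:crossing}
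Fix a snapshot $X$ and a threshold $\theta$. The sum of $\res_X(a,b)$ over all arcs that rise through $\theta$ and are currently not residual is at most $2K$.
\end{lemma}
\begin{proof}
Let $Y$ be the current state, and suppose $g_{XY}(a,b)>0$. Then $p_X(b)\le p_X(a)+c(a,b)$. The pair is disputed and $(b,a)$ is currently residual, so $\lambda(a)\le\lambda(b)-(c(a,b),0)$ by \eqref{eq:triangle}. Together these give $\Delta_X(a)\le\Delta_X(b)$.

So $g_{XY}$ does not enter the set $A=\{v:\Delta_X(v)\le\theta\}$. By Lemma~\ref{lem:difference}, at most $K$ units of $(f-f_X)^+$ enter $A$, and by conservation at most $K$ units leave it. An arc that is currently not residual has $\res_X=(f-f_X)+(\capa_X-\capa)$. Now sum over these arcs leaving $A$.
\end{proof}

\subsection{Classes and Blocks}

We keep several \emph{tables}. Each has an integer \emph{unit} $H\ge1$, and its own classes and blocks.

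\begin{definition}[Classes]
A \emph{class} $(X,m)$ consists of a home $X$, an integer $m$, and a set of vertices $v$ with $\lfloor p_X(v)/H\rfloor=m$. The classes of a table are disjoint. A vertex in such a class is \emph{covered}, and $X$ is \emph{its home}. It is \emph{volatile} if $f$ and $f_X$ differ on a pair containing it.
\end{definition}

\begin{definition}[Blocks]\label{def:blocks}
A \emph{family} consists of a class $(X,m)$, a snapshot $Y$, an integer $m'$, a decomposition of $g_{XY}$ into at most $K$ simple paths, and a set of \emph{members}. Each member $v$ belongs to the class, has $\lfloor p_Y(v)/H\rfloor=m'$, and is assigned to one path that contains it. Along each path, the members assigned to it are cut into runs of $z^{21}$, of which the last may be shorter. These runs are the \emph{blocks}. The blocks of a table are disjoint.
\end{definition}

\begin{lemma}[Few blocks are split]\label{lem:blocks}
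Fix a family and $\beta\in\Z^2$. At most $9K$ of its blocks contain vertices $w,y$ with $\lambda(w)\le\beta-(2H-2,0)$ and $\lambda(y)>\beta$.
\end{lemma}
\begin{proof}
Consider the $H$ thresholds $\theta_e=\beta-(m'H+H-1+e,0)$ for $0\le e<H$. Members have $m'H\le p_Y\le m'H+H-1$. So the vertices in the statement satisfy $\Delta_Y(w)\le\theta_e<\Delta_Y(y)$ for every $e$.

Trim each path to the part between its first and last assigned member. For an arc $(a,b)$ of a trimmed path, let $\sigma=c(b,a)+p_Y(b)-p_Y(a)$. As $(b,a)$ is residual in $Y$, we have $\sigma\ge0$. As $(a,b)$ is residual in $X$, the value $\sigma$ is at most the increase of $p_Y-p_X$ from $a$ to $b$. On members, $p_Y-p_X$ varies by at most $2H-2$. So the values $\sigma$ sum to at most $2H-2$ along each trimmed path.

Now traverse the trimmed paths backwards. All their pairs are disputed, since $f_X$ and $f_Y$ differ on them. If $(b,a)$ is currently residual, then \eqref{eq:triangle} gives $\Delta_Y(a)\le\Delta_Y(b)+(\sigma,0)$, so $(b,a)$ rises through at most $\sigma$ of the thresholds. By averaging, there is an $e$ such that the paths rise through $\theta_e$ at most $2K$ times on residual arcs. The paths use each arc $(b,a)$ at most $\res_Y(b,a)$ times. By Lemma~\ref{lem:crossing}, they therefore rise through $\theta_e$ at most $2K$ times on the other arcs.

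Each path crosses $\theta_e$ downward at most once more often than upward. So there are at most $9K$ crossings in total. The blocks occupy disjoint subpaths, and each block in the statement contains a crossing.
\end{proof}

Section~\ref{sec:dynamic} maintains the following.

\begin{invariant}\label{inv}
There are $z^{O(1)}$ snapshots, classes and families. The current state is reduced, and each snapshot was reduced when it was recorded.
\end{invariant}

By Lemma~\ref{lem:difference}, the current circulation and each snapshot then differ from $f_{X_1}$ on $O(nK)$ pairs. We store these differences as lists. So there are $nKz^{O(1)}$ disputed pairs, and we can list them and the volatile vertices in $nKz^{O(1)}$ time. Each table has at most $n/z^{21}+Kz^{O(1)}$ blocks.

\section{Searching the Residual Graph}\label{sec:search}

We now implement the search. It either succeeds quickly, or it stops and reports many vertices from which we can learn.

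\subsection{Boxes and Tables}

Let $M$ be the least power of two above $2n$, so all labels lie in $[0,M)^2$. We use three types of \emph{boxes}. Below, $H$ and $T$ are powers of two, $H$ divides $\ell$, and $T$ divides $\tau$.

\begin{center}
\begin{tabular}{c|l|c|c|c|c}
Type & Box & Corner & Capacity & Hop bound $h$ & Unit\\\hline
1 & $[\ell,\ell+H)\times[0,M)$, $z\le H\le M$ & $(\ell,0)$ & $n/z^2$ & $z$ & $H$\\
2 & $\{\ell\}\times[\tau,\tau+T)$, $z^4\le T\le M$ & $(\ell,\tau)$ & $n/z$ & $z^4$ & $1$\\
3 & $\{(\ell,\tau)\}$ & $(\ell,\tau)$ & $\infty$ & $z^7$ & $1$
\end{tabular}
\end{center}

The boxes form a tree under inclusion. A finalized vertex becomes a \emph{member} of the largest box that contains its label and is not yet full. A box is \emph{open} once it has a member.

There are at most $z^2$ full boxes of type 1. So $O(z^2)$ boxes of type 1 are open, and open boxes of type 2 use at most $z^3$ values of $\ell$. There are at most $z$ full boxes of type 2. So $O(z^3)$ boxes of type 2 and at most $z^5$ boxes of type 3 are open.

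There is one table for each $H$ in type 1, one for type 2 and one for type 3. This makes $O(\log n)$ tables. From now on, $H$ and $h$ denote the unit and hop bound of the table under discussion. In particular $H=1$ for types 2 and 3.

\paragraph{The DAG of a Table}
Let $\pr:\Z^2\to\Z^2$ set both coordinates to zero in type 1, set the second to zero in type 2, and be the identity in type 3. The \emph{offsets} are the integer points of $\pr([-h,h]\times[-h,0])$. Define $\len^\circ$ like $\len$, but count a pair as disputed only if two \emph{snapshots} disagree on it. Then $\len\le\len^\circ$, and $\len^\circ$ changes only when a snapshot is added. Fix a partition of $V$ into parts $V_1,\dots,V_z$ of size $n/z$.

The DAG has the following nodes:
\begin{itemize}
\item a node $(v,k,o)$ for each vertex $v$, each $0\le k\le h$ and each offset $o$;
\item a node $(B,o)$ for each block $B$ and each offset $o$;
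\item a target $v^*$ for each vertex $v$ in types 1 and 2, and targets $v^*_1,\dots,v^*_z$ in type 3.
\end{itemize}
It has three kinds of arcs.
\begin{itemize}
\item \emph{Block arcs} lead from $(B,o)$ to $(y,0,o)$ for all $y\in B$.
\item \emph{Inner arcs} lead from $(a,k,o)$ to $(b,k+1,o+\pr(\len^\circ(a,b)))$, if this node exists, $b$ is covered, and $(a,b)$ is residual in the home of $b$.
\item \emph{Final arcs} lead from $(u,k,0)$ to $v^*$, if $c(u,v)=0$, $u$ is covered, and $(u,v)$ is residual in the home of $u$. In type 3, the arc leads to the target $v^*_i$ with $u\in V_i$.
\end{itemize}
An inner or final arc is \emph{outdated} if its pair $(a,b)$ or $(u,v)$ is currently not residual. The DAG has $nz^{O(1)}$ nodes, and its paths have at most $h+2$ arcs. We preprocess it with Lemma~\ref{lem:filter}. Each open box gets its own filter on the DAG of its table.

\paragraph{Special Vertices}
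In each search and each table, every vertex becomes a \emph{hub} independently with probability $\Theta(\log n/h)$. A vertex is \emph{costly} if it is not covered, or if it is volatile but lies in no block and in no updated pair. A vertex is \emph{special} if it is the root $r$, a hub, costly, in a block, or in an updated pair. Thus a vertex that is not special is covered and not volatile.

A vertex $w$ is \emph{near} a box if
\begin{center}
\begin{tabular}{ll}
type 1: & $\ell-H\le\pi(w)<\ell+2H$,\\
type 2: & $|\pi(w)-\ell|\le h$ and $\tau-h\le\rho(w)<\tau+T$,\\
type 3: & $|\pi(w)-\ell|\le h$ and $\tau-h\le\rho(w)\le\tau$.
\end{tabular}
\end{center}
Its \emph{entry node} is then $(w,0,o)$ with $o=\pr(\lambda(w)-\text{corner})$. Every member of a box is near it.

\subsection{The Algorithm}

Call a pair \emph{explicit} if it is disputed, is updated, or has nonzero cost. Let $\key(v)=\lambda(v)-(p(v),0)$. Keys do not decrease along shortest paths, since $p$ is feasible.

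We run Dijkstra's algorithm on these keys, starting from $r$ with key $(0,0)$. Besides vertices with their tentative keys, the heap holds \emph{requests}. At equal keys, vertices are extracted before requests. We stop when the heap is empty or its minimum is at least $(D,0)$, and give all remaining vertices $\pi(v)=p(v)+D$. Only currently residual arcs are ever relaxed.

\paragraph{Extracting a Vertex $u$}
\begin{enumerate}
\item Finalize $u$ and relax its explicit arcs.
\item Make $u$ a member of its box, and relax the arcs from $u$ to the \emph{subscribers} of this box. If $u$ is not covered in the table of the box, relax all arcs leaving $u$.
\item For each open box, \emph{register} every finalized special vertex $w$ near it that is not yet registered there. Let $(w,0,o)$ be its entry node. If $w$ lies in a block $B$ and the filter has not deleted the arc from $(B,o)$ to this node, make $(B,o)$ a source. Otherwise make the entry node a source. No node is added twice. As soon as more than $n/z^7$ distinct costly vertices are registered in the boxes of one table, \emph{abort} the search.
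\item For each open box, mark targets until no unmarked target is reachable. For each new mark, of a target of $v$, insert a request with key $\text{corner}+(0,1)-(p(v),0)$. Then, with probability $n^{-0.55}$, \emph{inspect} the mark: get a path to the target from the filter, and delete its outdated arcs and its block arc, if it has one. If the deleted block arc led to the entry node of a registered vertex, make that node a source.
\end{enumerate}

\paragraph{Extracting a Request for $v$}
If $v$ is finalized, discard the request. Otherwise we \emph{serve} it. In types 1 and 2, $v$ becomes a subscriber of the box, and we relax the arcs from its current members to $v$. In type 3, for the target $v_i^*$, we relax the arcs from all finalized vertices of $V_i$ to $v$.

\subsection{Correctness}

Before sampling the hubs, fix a shortest path tree from $r$ with respect to $\len$. With high probability, every path of $h$ arcs in this tree contains a hub, for each table. We condition on this event.

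\begin{lemma}\label{lem:correct}
Before each extraction, and when the search stops, every vertex $v$ that is not finalized and has $\key(v)<(D,0)$ is witnessed by a heap element of key at most $\key(v)$. Consequently, vertices are finalized with their true labels, and a search that does not abort is correct.
\end{lemma}
\begin{proof}
Tentative keys come from actual paths, so the first claim implies the others. We prove it by induction over the extractions. We may replace $v$ by the first vertex on its tree path that is not finalized. If $v=r$ we are done, so let $u$ be its parent. If $(u,v)$ has been relaxed, then $v$ is in the heap with its true key.

Otherwise $(u,v)$ is not explicit, and $u$ is covered in the table of its box. Let $w$ be the last special vertex of this table on the tree path to $u$. It is finalized, and it is at most $h$ arcs before $u$. Each arc changes $\pi$ by at most one and raises $\rho$ by zero or one. So $w$ is near the box of $u$, and it is registered. Its entry node is a source, or the head of an undeleted block arc from a source.

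Consider a tree arc $(a,b)$ between $w$ and $u$. The vertex $b$ is covered, is not volatile, and lies in no updated pair. So the pair has the same flow and capacities now as in the home of $b$. Hence $(a,b)$ is residual in that home, and $\len^\circ(a,b)=\len(a,b)$. The tree path therefore gives a path of inner arcs from the entry node of $w$ to a node $(u,k,0)$. The pair $(u,v)$ has cost zero and is neither disputed nor updated, so a final arc follows. None of these arcs is outdated, so none is deleted.

Thus the corresponding target of $v$ is marked. Its request has key at most $\lambda(u)+(0,1)-(p(v),0)=\key(v)$. If the request is still in the heap, we are done. Suppose it has been served. In types 1 and 2, $v$ is then a subscriber, so $(u,v)$ has been relaxed, a contradiction. In type 3, the request has key exactly $\key(v)$, and $\key(u)<\key(v)$. By induction, $u$ was finalized when the request was extracted. So again $(u,v)$ has been relaxed.
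\end{proof}

In particular, when a request for $v$ is served, its key is at most $\key(v)$. This means
\begin{equation}\label{eq:served}
\lambda(v)\ge\text{corner}+(0,1).
\end{equation}

\subsection{Wrong Marks Are Rare}

Fix a box. To each node $x=(v,k,o)$ we attach a \emph{promise}
\[
\beta(x)=\begin{cases}(\ell+(k+4)H,\ k)&\text{in type 1,}\\(\ell,\tau+T+k)+o&\text{in type 2,}\\(\ell,\tau)+o&\text{in type 3.}\end{cases}
\]
The node is \emph{honest} if $\lambda(v)\le\beta(x)$. The following two properties are immediate in each type, using $|c|\le1$ and $\len\le\len^\circ$.
\begin{itemize}
\item[(P1)] An inner arc from $x$ to $x'$, for the pair $(a,b)$, has $\beta(x')\ge\beta(x)+\len(a,b)+(H-1,0)$.
\item[(P2)] A near vertex $w$ with entry node $x$ has $\lambda(w)\le\beta(x)-(2H-2,0)$.
\end{itemize}

\begin{definition}
The following arcs of the DAG are \emph{bad} for the box:
\begin{enumerate}
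\item an inner arc from an honest node to a node that is not honest;
\item an outdated final arc from an honest node $x$ to a target of $v$, if $\lambda(v)>\beta(x)+(H-1,0)$;
\item a block arc from $(B,o)$ to a node that is not honest, if $B$ contains a near vertex whose entry node has offset $o$.
\end{enumerate}
\end{definition}

By \eqref{eq:triangle} and (P1), bad inner arcs are outdated. So an inspection deletes every bad arc on its path. The set of bad arcs does not depend on the random choices of the search.

\begin{lemma}\label{lem:bad}
Each box has $Kz^{O(1)}$ bad arcs.
\end{lemma}
\begin{proof}
There are $z^{O(1)}$ choices of layers $k$, offsets, classes and families. We fix them and count.

Take a bad inner arc from $x$ to $x'$, for the pair $(a,b)$, where $b$ is in the class $(X,m)$. The arc $(a,b)$ is residual in $X$. So $p_X(b)\le mH+H-1$ and $p_X(a)\ge mH-c(a,b)$. Let $\theta=\beta(x')-(mH+H-1,0)$. As $x'$ is not honest, $\Delta_X(b)>\theta$. As $x$ is honest, (P1) gives
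\[
\Delta_X(a)\le\beta(x)+(c(a,b)-mH,0)\le\theta.
\]
By Lemma~\ref{lem:crossing}, there are at most $2K$ such arcs.

Take a bad final arc from $x$, for the pair $(u,v)$, where $u$ is in the class $(X,m)$. The arc $(u,v)$ has cost zero and is residual in $X$. So $p_X(u)\ge mH$ and $p_X(v)\le p_X(u)\le mH+H-1$. For $\theta=\beta(x)-(mH,0)$ we get $\Delta_X(u)\le\theta<\Delta_X(v)$. Again there are at most $2K$ such arcs.

Finally, all nodes $(y,0,o)$ with the same offset have the same promise $\beta$. If a bad block arc leaves $(B,o)$, then by (P2) the block $B$ is one of those counted in Lemma~\ref{lem:blocks}. Each family has at most $9K$ of them, and each has at most $z^{21}$ arcs.
\end{proof}

Call a mark \emph{good} if, when it is made, some undeleted path without bad arcs leads from a source to the target. Otherwise call it \emph{wrong}.

\begin{lemma}\label{lem:wrong}
With high probability, each box has $n^{0.95}z^{O(1)}$ wrong marks and $n^{0.45}z^{O(1)}$ inspections and deleted arcs.
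\end{lemma}
\begin{proof}
Each wrong mark is inspected with probability $n^{-0.55}$, using a fresh coin. If so, a further bad arc is deleted. By Lemma~\ref{lem:bad}, this can happen only $Kz^{O(1)}$ times. A Chernoff bound gives the first claim. A box has at most $nz$ marks in total, and an inspection deletes at most $h+2$ arcs. This gives the second claim.
\end{proof}

\begin{lemma}\label{lem:good}
For each vertex $v$, the number of served requests that come from good marks is $O(z\log n)$ in type 1, $O(\log n)$ in type 2, and at most one in type 3.
\end{lemma}
\begin{proof}
Consider the path of a good mark. Entry nodes are honest by (P2), and the path has no bad arc. So its last node $x=(u,k,0)$ before the target is honest. The final arc is not bad either, so one of the following holds:
\begin{itemize}
\item[(a)] $\lambda(v)\le\beta(x)+(H-1,0)$, or
\item[(b)] $(u,v)$ is residual and has cost zero, so $\lambda(v)\le\lambda(u)+(0,1)\le\beta(x)+(0,1)$.
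\end{itemize}
We combine this with \eqref{eq:served}.

In type 1 we get $\ell\le\pi(v)\le\ell+(z+5)H$, which leaves $O(z)$ boxes for each $H$. In type 2 we get $\pi(v)=\ell$ and $\tau\le\rho(v)\le\tau+T+h+1$. As $h\le T$, this leaves $O(1)$ boxes for each $T$.

In type 3 we have $\beta(x)=(\ell,\tau)$, and \eqref{eq:served} rules out (a). So (b) holds, with $\lambda(u)=(\ell,\tau)$ and $\lambda(v)=(\ell,\tau+1)$. The request thus has key $\key(v)$. Since $p(v)\le p(u)$, we have $\key(u)<\key(v)$, so $u$ is finalized by Lemma~\ref{lem:correct}. It lies in the part $V_i$ named by the target, so serving the request gives $v$ its true key. Any other such request for $v$ has the same key, and is extracted only after $v$.
\end{proof}

\subsection{Time Complexity}

\begin{theorem}\label{thm:search}
Under Invariant~\ref{inv}, a search finishes correctly or aborts within $\tO(n^2/z)+n^{1.95}z^{O(1)}$ time, with high probability.
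\end{theorem}
\begin{proof}
Correctness is Lemma~\ref{lem:correct}. Recall that $O(z^5)$ boxes are open.

\paragraph{Relaxations}
Explicit arcs cost $nKz^{O(1)}$. A vertex that relaxes all its arcs is costly and is then registered in its own box. So these vertices cost $\tO(n^2/z^7)$ in total. A served request causes at most $n/z^2$ relaxations in type 1, and at most $n/z$ in types 2 and 3, including those from later members. By Lemma~\ref{lem:good}, good marks cost $\tO(n^2/z)$. By Lemma~\ref{lem:wrong}, wrong marks cost $n^{1.95}z^{O(1)}$.

\paragraph{Sources}
Apart from the term $O(d)$, which is counted below, adding a source costs $O(n)$ in types 1 and 2, and $O(nz)$ in type 3. With high probability a table has $\tO(n/h)$ hubs.
\begin{itemize}
\item In type 1, a hub is near at most three boxes of its table. The total is $\tO(n/z)\cdot n$.
\item In type 2, a hub is near at most two boxes for each $\ell$ and $T$, and at most $z^3$ values of $\ell$ occur. The total is $\tO(z^3\cdot n/z^4)\cdot n$.
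\item In type 3, the total for hubs is $\tO(z^5\cdot n/z^7)\cdot nz$.
\item Costly vertices cost $O(z^5\cdot n/z^7)\cdot nz$, because of the abort rule.
\item Each block has $O(z^{14})$ nodes. So block nodes cost $O(z^5\cdot z^{14})\cdot(n/z^{21}+Kz^{O(1)})\cdot nz$.
\item The root, the vertices of updated pairs, and the at most one extra source per inspection cost $n^{1.45}z^{O(1)}$.
\end{itemize}
All of these are within the claimed bound.

\paragraph{Other Operations}
A filter has $N=nz^{O(1)}$ nodes and $d=n^{0.45}z^{O(1)}$ deleted arcs. Its deletions and path queries cost $n^{1.9}z^{O(1)}$. There are $nz^{O(1)}$ sources, marking attempts, requests and nearness tests, each with a further cost of $\tO(d)$.
\end{proof}

\section{Dynamic Algorithm}\label{sec:dynamic}

It remains to say what we learn from an aborted search, and to show that searches rarely abort.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
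By Lemma~\ref{lem:network}, we may work with a network on $n$ vertices. We compute the first state with a static algorithm.

\paragraph{Start of a Phase}
Discard all snapshots, classes and blocks. Record the current state as $X_1$ and preprocess the DAGs.

\paragraph{Update}
Apply Lemma~\ref{lem:update}, using the search of Section~\ref{sec:search}. If the search aborts, perform the learning step below. Then process the update anew, this time using plain Dijkstra.

In either case, let $S$ be the set of pairs on which the new circulation and the homes do not all agree. It has size $nKz^{O(1)}$. By Lemma~\ref{lem:reduced}, we can change the circulation on $S$ so that the state is reduced, in $n^{1.4+o(1)}z^{O(1)}$ time. The cost stays optimal, so the potential stays feasible.

\paragraph{Learning}
Suppose the search aborts because of some table. Let $C$ be the set of more than $n/z^7$ costly vertices registered in its boxes. Compute $\pi$ for this search by plain Dijkstra. Every vertex of $C$ is near one of $O(z^5)$ boxes, so $\lfloor\pi/H\rfloor$ takes only $z^{O(1)}$ values on $C$.
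\begin{enumerate}
\item Record the snapshot $Y=(\capa,f,\pi)$, which is reduced. Consider a covered vertex of $C$, with home $X$. It is volatile and lies in no updated pair. By Lemma~\ref{lem:difference}, it lies on one of at most $K$ paths that decompose $g_{XY}$. Group these vertices by their class and by $\lfloor\pi/H\rfloor$. Each group becomes a new family, with blocks as in Definition~\ref{def:blocks}.
\item Let $j$ be the number of homes. Compute a circulation $f^*$ that minimizes $\Psi_j$ among all circulations, using Lemma~\ref{lem:reduced} with all pairs. Record the home $X_{j+1}=(\capa,f^*,\pi)$. Put each uncovered vertex $v\in C$ into the new class $(X_{j+1},\lfloor\pi(v)/H\rfloor)$. Replace the current circulation by $f^*$. The current state is again reduced.
\item Rebuild and preprocess the DAGs of all tables.
\end{enumerate}
A learning step takes $n^{2.372}z^{O(1)}$ time.

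\paragraph{Number of Learning Steps}
In a learning step, each vertex of $C$ either becomes covered or joins a block of the table. Within a phase, each of the two happens to a vertex at most once per table. So each table causes at most $2z^7$ learning steps, and a phase has $O(z^7\log n)$ of them. Each adds two snapshots and $z^{O(1)}$ classes. It adds at most one family for each existing class and each of the $z^{O(1)}$ values of $\lfloor\pi/H\rfloor$. This establishes Invariant~\ref{inv}.

\paragraph{Time}
Starting a phase and all its learning steps cost $n^{2.372}z^{O(1)}$. We charge this to the $K$ updates of the previous phase, or to the preprocessing in the case of the first phase. With Theorem~\ref{thm:search}, the amortized update time is
\[
\tO(n^2/z)+n^{1.95}z^{O(1)}+n^{1.972}z^{O(1)}.
\]
For $z=\Theta(n^\delta)$ with a sufficiently small constant $\delta>0$, this is $O(n^{2-\delta/2})$, and the preprocessing time is $O(n^{2.4})$.

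\paragraph{Adaptivity}
The hubs and the inspection coins are drawn afresh for each search, after its state, root and bound $D$ are fixed. The only randomness that persists is in the arc weights, and Lemma~\ref{lem:filter} allows adaptive operations. All other bounds hold for every sequence of states. A union bound over polynomially many updates completes the proof.
\end{proof}

\section*{AI Disclosure}
This paper and its proofs were produced by an AI model, Claude. They have not been checked by a referee or a proof assistant.

\end{document}
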